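# ℚ-Fano threefolds of genus at least 13

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify ℚ-Fano threefolds $X$ with $\dim|-K_X|\ge14$, of arbitrary Fano index. They form exactly 23 deformation families.

## 1. Introduction

This note classifies the Fano threefolds of large genus that can occur as outputs of the minimal model program. A *ℚ-Fano threefold* is a projective threefold $X$ with terminal ℚ-factorial singularities, Picard number one and ample $-K_X$. Its *genus* is $g=h^0(-K_X)-2$. Its *Fano index* is the largest integer $q$ such that $-K_X\equiv qA$ for a Weil divisor $A$.

By Iskovskikh's classification [IP], there are five smooth families with $g\ge13$. Singular threefolds have been studied one index at a time. Prokhorov [P3] classified those with $q=7$ and $g\ge14$. His earlier papers [P1], [P2] cover $q\ge8$ with $g\ge11$, and $q=6,5,4,3$ with $g\ge16,19,22,21$, respectively. Prokhorov and Reid [PR] treated $q=2$ with $\dim|A|\ge4$. For $q=1$, Takagi [T] bounded the genus, assuming that $X$ has quotient singularities and an anticanonical K3 surface. We treat all indices together.

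**1.1. Theorem.** *ℚ-Fano threefolds of genus $g\ge13$ form exactly 23 deformation families. They are listed in Table 1, and all of them have $\operatorname{Cl}(X)=\mathbb Z\cdot A$. In particular, the table contains every ℚ-Fano threefold with $(-K_X)^3\ge27$.*

**Table 1.** Here $\mathbf B$ is the basket of singularities.

| No. | $q$ | $X$ | $\mathbf B$ | $A^3$ | $g$ |
|---|---|---|---|---|---|
| 1° | 2 | $X_3\subset\mathbb P^4$ | ∅ | 3 | 13 |
| 2° | 2 | $X_{2,2}\subset\mathbb P^5$ | ∅ | 4 | 17 |
| 3° | 2 | $\operatorname{Gr}(2,5)\cap\mathbb P^6$ | ∅ | 5 | 21 |
| 4° | 2 | $X\subset\mathbb P(1^5,2^2,3)$, see [PR] | (3) | 10/3 | 14 |
| 5° | 3 | $X_4\subset\mathbb P(1^3,2^2)$ | (2,2) | 1 | 14 |
| 6° | 3 | $X_3\subset\mathbb P(1^4,2)$ | (2) | 3/2 | 21 |
| 7° | 3 | $X_2\subset\mathbb P^4$ | ∅ | 2 | 28 |
| 8° | 4 | $X\subset\mathbb P(1^2,2^2,3,4,5,7)$, see §7 | (7) | 3/7 | 14 |
| 9° | 4 | $X\subset\mathbb P(1^2,2^2,3^2,4,5)$, see §7 | (3,5) | 7/15 | 15 |
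| 10° | 4 | $X_4\subset\mathbb P(1^3,2,3)$ | (3) | 2/3 | 22 |
| 11° | 4 | $\mathbb P^3$ | ∅ | 1 | 33 |
| 12° | 5 | $X_6\subset\mathbb P(1^2,2,3,4)$ | (2,4) | 1/4 | 16 |
| 13° | 5 | $X\subset\mathbb P(1^2,2,3^2,4,5,7)$, see §7 | (7) | 2/7 | 18 |
| 14° | 5 | $X_4\subset\mathbb P(1^2,2^2,3)$ | (2,2,3) | 1/3 | 21 |
| 15° | 5 | $\mathbb P(1^3,2)$ | (2) | 1/2 | 32 |
| 16° | 6 | $X_6\subset\mathbb P(1^2,2,3,5)$ | (5) | 1/5 | 22 |
| 17° | 7 | $X_6\subset\mathbb P(1,2,3^2,4)$ | (2,3,3,4) | 1/12 | 14 |
| 18° | 7 | $X_6\subset\mathbb P(1,2^2,3,5)$ | (2,2,2,5) | 1/10 | 17 |
| 19° | 7 | $\mathbb P(1^2,2,3)$ | (2,3) | 1/6 | 29 |
| 20° | 8 | $X_6\subset\mathbb P(1,2,3^2,5)$ | (3,3,5) | 1/15 | 17 |
| 21° | 9 | $X_6\subset\mathbb P(1,2,3,4,5)$ | (2,4,5) | 1/20 | 18 |
| 22° | 11 | $\mathbb P(1,2,3,5)$ | (2,3,5) | 1/30 | 22 |
| 23° | 13 | $\mathbb P(1,3,4,5)$ | (3,4,5) | 1/60 | 18 |

The proof combines the papers above with Sarkisov links and the following technical result.

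**1.2. Theorem.** *A ℚ-Fano threefold of genus $g\ge9$ has arbitrarily small deformations $X$ with the following properties. The singularities of $X$ are cyclic quotients, and there is a quasi-smooth K3 surface $S\in|-K_X|$ such that $\operatorname{Cl}(X)\to\operatorname{Cl}(S)$ is an isomorphism.*

Takagi [T] proved that $g\le8$ for a non-Gorenstein ℚ-Fano threefold with $q=1$, quotient singularities and an anticanonical Du Val K3 surface. Theorem 1.2 removes the last two assumptions.

**1.3. Corollary.** *A non-Gorenstein ℚ-Fano threefold of Fano index one has genus at most $8$.*

**1.4. Remark.** In rows 8°, 9° and 13° we describe a general member of the family. In the other rows the description holds for every member. Existence for codimension 4 candidates of index at least 4 is due to Coughlan and Ducat [CD]. The new assertions are that the list is complete and that each of these three rows is a single family.

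**1.5. Remark.** Links from Kawamata blowups in the presence of a K3 surface are used in [T]. The idea of comparing $X$ with the target of a link comes from [Al] and [P1]–[P3]. The equations of §7 are modelled on [PR] and [D].

## 2. Preliminaries

We work over $\mathbb C$. Put $d=(-K_X)^3$ and $p_k=h^0(kA)$.

**2.1. Riemann–Roch** (see [R]). For a basket point $P=\frac1r(1,-1,c)$ put $\ell_P(j)=\bar j(r-\bar j)/2r$, where $\bar j$ is the residue of $j$ modulo $r$. Then
$$d=2g-2+2\sum\ell_P(c).$$
The inequality $c_1^3<3c_1c_2$ of H. Liu and J. Liu [LL] reads
$$d<3\Bigl(24-\sum(r-1/r)\Bigr).\tag{2.1}$$
Since $2\ell_P(c)\le(r-1/r)/3$, we get
$$d<\tfrac95(g+3).\tag{2.2}$$
So $d\ge27$ implies $g\ge13$. For $g\ge13$, inequality (2.1) also gives
$$\sum\theta_P<16,\qquad\text{where }\theta_P=\tfrac53,\ \tfrac{26}9,\ r\ \text{ for }\ r=2,\ r=3,\ r\ge4.\tag{2.3}$$

Assume that $\operatorname{Cl}(X)=\mathbb Z\cdot A$. Then $\gcd(q,r)=1$. Define $0<b\le r/2$ by $qb\equiv\pm c \pmod r$. For $k>0$,
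$$p_k-p_{k-q}=2+\tfrac12k^2qA^3-\sum\ell_P(kb).\tag{2.4}$$
Define $0<a<r$ by $qa\equiv1\pmod r$. For $q\ge3$, the equality $\chi(-A)=0$ gives
$$A^3=\frac{12}{q(q-1)}-\sum s_P,\qquad s_P=\frac{12}{(q-1)(q-2)}\Bigl(\bigl(a-\tfrac1q\bigr)\frac{r^2-1}{12r}-\sum_{j=1}^{a-1}\ell_P(jc)\Bigr).\tag{2.5}$$

**2.2. Theorem.** *A ℚ-Fano threefold with $g\ge13$ is one of the varieties of Table 1 in each of the following situations:*

1. *$X$ is Gorenstein* [IP], [N];
2. *$q\ge8$, or $q=7,6,5,4,3$ and $g\ge14,16,19,22,21$, respectively* [P1], [P2], [P3];
3. *$\operatorname{Cl}(X)\simeq\mathbb Z$, $q=2$ and $p_1\ge5$* [PR];
4. *$\operatorname{Cl}(X)\simeq\mathbb Z$ and $(q,\mathbf B)=(3,(2,2))$ or $(5,(2,4))$* [CF], [Sa].

These situations cover all rows except 8°, 9° and 13°.

**2.3. Lemma.** *Let $g\ge13$ and suppose that $\operatorname{Cl}(X)$ has torsion. Then $q\le3$, and some $2$-torsion class is nontrivial at a basket point of index $2$.*

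*Proof.* Let $T$ have prime order. From $\chi(T)=\chi(K_X+T)=0$ we get $\sum\ell_P(j_P)=2$, where $j_P$ is the local class of $T$. For $r\ge3$ we have $8\ell_P\le\theta_P$. So by (2.3), $j_P\ne0$ at some point of index 2.

By [P4, Propositions 3.1, 3.2], one has $g\le12$ if $q\ge5$ and there is torsion, and also if $q=4$ and there is a point of even index. ∎

**2.4. Lemma.** *Let $g\ge13$ and $q\ge4$. If Theorem 2.2 does not apply to $X$, then $X$ has one of the numerical types of Table 2. In cases (a)–(i) we have $p_1=2$. In case (j) we have $(p_1,\dots,p_6)=(1,2,3,5,7,11)$.*

**Table 2.** The last three columns are explained in §4.

| | $q$ | $\mathbf B$ | $A^3$ | $g$ | $p_2$ | $r$ | $m$ | $\varepsilon$ |
|---|---|---|---|---|---|---|---|---|
| (a) | 4 | (7) | 3/7 | 14 | 5 | 7 | 1 | 1 |
| (b) | 4 | (3,5) | 7/15 | 15 | 5 | 5 | 3 | 1 |
| (c) | 5 | (7) | 2/7 | 18 | 4 | 7 | 2 | 1 |
| (d) | 4 | (7,7) | 3/7 | 13 | 4 | 7 | 1 | 1 |
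| (e) | 4 | (5,7) | 18/35 | 16 | 5 | 7 | 1 | 1 |
| (f) | 4 | (3,3,5) | 8/15 | 17 | 5 | 3 | 1 | 2 |
| (g) | 5 | (2,9) | 5/18 | 17 | 4 | 9 | 1 | 1 |
| (h) | 4 | (9) | 5/9 | 18 | 6 | 9 | 3 | 1 |
| (i) | 4 | (5,5) | 3/5 | 19 | 6 | 5 | 3 | 1 |
| (j) | 7 | (2,2,3,12) | 1/12 | 13 | 2 | 12 | 4 | 1 |

*Proof.* By Lemma 2.3 the class group is torsion free. For $q=7$, see [P3, Table 1]. For $q=4,5,6$, formula (2.5) gives the values below. For each $r$ they are listed in order of increasing $b$.

- $q=4$, values of $rs_P$. **3**: 1. **5**: −1, 1. **7**: 2, 8, 4. **9**: −2, −8, 4. **11**: 3, 1, 27, 15, 9. **13**: −3, 1, −27, 17, 3, 9. **15**: 4, 16, 64, 16.
- $q=5$, values of $5rs_P$. **2**: 1. **3**: 1. **4**: 5. **6**: −5. **7**: 1, 11, 16. **8**: 1, 1. **9**: 10, 40, 25. **11**: −10, −40, 20, 5, 25. **12**: 1, 61. **13**: 1, −9, 61, 16, −14, 36. **14**: 15, 135, 25.
- $q=6$, values of $5rs_P$. **5**: 5, 5. **7**: −5, 1, 4. **11**: 10, 40, 13, 28, 19. **13**: −10, −40, 14, −4, 23, 17.

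Run through the baskets allowed by (2.3). Keep those for which $\operatorname{lcm}(r)A^3$ and $p_1$ are integers, (2.1) holds, and $g\ge13$. The types not covered by Theorem 2.2 are (a)–(i). ∎

**2.5. Deformations.** Deformations of $X$ are unobstructed [S1]. Small deformations are ℚ-factorial [KM, 12.1.10] and have the same basket.

They also have the same class group. Indeed, $\operatorname{Cl}(X)=H^2(\mathcal X,\mathbb Z)$, where $\mathcal X$ is the stack of local index one covers, and the Milnor fibres of these covers are 2-connected. Hence $q$, $g$ and the $p_k$ are preserved.

## 3. Anticanonical K3 surfaces

In this section $g\ge9$. By [Al, Theorem 2.18], if $h^0(-K_X)\ge3$, then $|-K_X|$ has no fixed components and is not composed with a pencil.

Let $S\in|-K_X|$ be general. Let $\pi\colon V\to X$ be a log resolution of the linear system, and let $N\subset V$ be the proper transform of $S$.

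**3.1. Lemma.** *$H^1(N,\mathcal O_N)=0$. Consequently, $H^0(N,\Omega^1_V|_N)=0$.*

*Proof.* If $N$ is big, this follows from Kawamata–Viehweg vanishing. Otherwise, after further blowups, $N=h^*C$. Here $h\colon V\to W$ has connected fibres, $W$ is a smooth rational surface, and $C$ is a smooth nef and big curve with $h^0(W,C)=g+2$. Kollár's vanishing theorem and the equality $R^1h_*\omega_V=\omega_W$ [Ko] give
$$h^1(\mathcal O_N)=h^1(K_V+N)=h^0(K_W+C)=g(C).$$

Suppose that $g(C)>0$. Since $H^1(\mathcal O_S)=0$, the surface $S$ is not Du Val. As $\omega_S$ is trivial, $N$ is then birationally ruled, and the fibres of $N\to C$ are rational. Their images in $X$ have anticanonical degree at least 2. Hence $2C^2\le d<2g+4$ by (2.2).

Since $h^0(\mathcal O_C(C))=g+1$, the curve $C$ is elliptic and $C^2=g+1\ge10$. But a smooth elliptic curve on a rational surface has self-intersection at most 9.

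The second assertion follows from the conormal sequence. ∎

By [S2], $X$ deforms to a threefold whose singular points are cyclic quotients or points of type $A_{1,2}/4$. The latter is the singularity
$$\{x_1x_5+x_3^2+x_2^3=0\}/\boldsymbol\mu_4,$$
where $\boldsymbol\mu_4\subset\mathbb C^*$ acts on $x_i$ with weight $i$.

**3.2. Lemma.** *If $X$ has only these singularities, then $H^2(X,T_X)=0$.*

*Proof.* Let $U$ be the smooth locus. By Serre duality we must show that every $\eta\in H^1(U,\Omega^1\otimes\omega)$ is zero.

Blow up each $A_{1,2}/4$ point with weights $i/4$, and then resolve the quotient points by successive Kawamata blowups. Call the result $V_0$. Each step has discrepancy less than 1, so anticanonical sections lift to $V_0$.

We claim that $\eta$ extends to $H^1(V_0,\Omega^1\otimes\omega)$. The question is local. At a quotient point, the group $H^1(\Omega^1\otimes\omega)$ of a punctured neighbourhood vanishes. At an $A_{1,2}/4$ point it is dual to $T^1=\mathbb C\cdot x_2$, which has weight $-4$. So it has weight $4$.

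The weighted blowup is the total space of $\mathcal O_E(-4)$ over the quasi-smooth sextic $E\subset\mathbb P(1,5,3,2)$. On this orbifold, $\Omega^1(\log E)\otimes\omega(E)$ is equivariantly pulled back from $E$. Hence classes of positive weight extend to $H^1(\Omega^1(\log E)\otimes\omega)$. Their residues lie in $H^1(\mathcal O_E(-1))=0$. This proves the claim.

We may assume that $V$ dominates $V_0$. The pullback of $\omega_{V_0}$ is contained in $\mathcal O_V(-N)$, so $\eta$ gives a class $\eta_V\in H^1(\Omega^1_V(-N))$. By Lemma 3.1, this group injects into $H^1(\Omega_V^1)=\operatorname{Pic}(V)\otimes\mathbb C$.

The image of $\eta_V$ is the pullback of $s\eta\in H^1(\Omega^1_{V_0})$, where $s$ is the equation of $S$. The class $s\eta$ vanishes on a complete curve in $S\cap U$. So the image is $\sum c_iB_i$, with the divisors $B_i$ lying over $\operatorname{Sing}X$.

This sum restricts to zero on $N$. The curves $B_i\cap N$ are contracted by $\pi$, so by negative definiteness $c_i=0$ whenever $B_i$ meets $N$. Therefore $\eta_V$ is a sum of classes supported on the $B_i$.

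Thus $\eta$ vanishes on $U\setminus\operatorname{Bs}|-K_X|$. The base locus has codimension at least 2, so $\eta=0$. ∎

By Lemma 3.2 and unobstructedness, the local deformations $x_1x_5+x_3^2+x_2^3+tx_2$ globalize. So *from now on we assume that $X$ has only quotient singularities.*

**3.3. Lemma.** *Suppose that $S$ is not normal. Then all anticanonical divisors are singular along some curve $\Gamma\simeq\mathbb P^1$ such that $\mathcal Q:=\mathcal O_X(-K_X)|_\Gamma/\mathrm{torsion}$ has degree $-1$.*

*Proof.* Write $\pi^*S=N+B$. Choose a small general effective exceptional ℚ-divisor $B'$ with $-B'$ relatively ample. For $0\le t\le1$ put
$$D_t=K_V+\lceil-2\pi^*K_X-tB-B'\rceil.$$
The divisor being rounded is ample, so $\mathcal O(D_t)$ has no higher cohomology and no higher direct images.

The subsheaf $\pi_*\mathcal O(D_t)\subset\mathcal O(-K_X)$ contains all global sections. It is the whole sheaf for $t=0$. It is a proper subsheaf for $t=1$, because $S$ is singular along a base curve.

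At the first value of $t$ where this subsheaf drops, a single prime divisor $G$ is subtracted from $D_t$. The resulting quotient of $\mathcal O(-K_X)$ is a nonzero torsion free sheaf on $\Gamma=\pi(G)$ with no cohomology. Hence $\Gamma$ is a curve and the quotient is $\mathcal Q$. Moreover $a(G,X,S)\le-1$, so $S$ is singular along $\Gamma$.

Let $\nu\colon S^\nu\to S$ be the normalization and let $\mathfrak c\simeq\nu_*\omega_{S^\nu}$ be the conductor. We have $H^1(\mathcal O_S)=0$ and $H^2(\mathfrak c)\simeq H^2(\mathcal O_S)$. So $H^1(\mathcal O_S/\mathfrak c)=0$ and $\Gamma\simeq\mathbb P^1$. Since $\mathcal Q$ has no cohomology, its degree is $-1$. ∎

**3.4. Lemma.** *In this situation, let $\mathcal T\subset T_X$ be the sheaf of vector fields preserving $\Gamma$. Then $H^1(\mathcal T)\to H^1(T_X)$ is not surjective.*

*Proof.* It suffices to show that $H^1(T_X/\mathcal T)\ne0$ and $H^2(\mathcal T)=0$.

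The first is a degree count in the style of [M]. Let $P_1,\dots,P_n$ be the singular points of $X$ on $\Gamma$, and put $\bar T=T_X|_\Gamma/\mathrm{torsion}$. The map $\bigwedge^3\bar T\to\mathcal Q$ vanishes at each $P_i$. Indeed, in coordinates of weights $(1,-1,c)$, each term of the determinant contains a product of functions of weights $1$ and $-1$. Thus $\deg\bar T\le-1-n$.

Near $P_i$, parametrize the preimage of $\Gamma$ by $x_j=t^{\lambda_j}u_j(t)$ or $x_j=0$, where $t$ is a parameter on $\Gamma$ and the $u_j$ are units. These units lift to $X$, so a coordinate change makes $u_j=1$. Then $\Gamma$ is a monomial curve, and $\sum\lambda_jx_j\partial_j$ restricts to $t\partial_t$.

Hence the image of $\mathcal T$ in $\bar T$ has degree at least $2-n$. So $T_X/\mathcal T$ is a rank 2 bundle on $\Gamma$ of degree at most $-3$, and its $H^1$ is nonzero.

For the second assertion, work on the orbifold $\mathcal X$. Let $\mathfrak a\subset\mathcal O_{\mathcal X}$ be the preimage of the conductor $\mathfrak c$ of $S$. There is an exact sequence
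$$0\to\Omega^2_{\mathcal X}\to T\otimes\mathfrak a\to T\otimes\mathfrak c\to0.$$

The group $H^2(T\otimes\mathfrak c)$ is dual to $H^0(S^\nu,\nu^*\Omega^1_{\mathcal X})$. A section of the latter sheaf induces a regular 1-form on $N$, which is zero by Lemma 3.1. So it induces a section of $\mathcal O_N(-N)$ away from the curves contracted by $\pi$. This section vanishes on the preimage of a general hyperplane section of $X$, where $-N$ has negative degree. Hence $H^2(T\otimes\mathfrak c)=0$.

The map $H^1(T\otimes\mathfrak c)\to H^2(\Omega^2_{\mathcal X})=\mathbb C$ is dual to the restriction of the ample class to $S^\nu$, so it is onto. Thus $H^2(T\otimes\mathfrak a)=0$. The quotient of $\mathcal T$ by $T\otimes\mathfrak a$ is supported in dimension at most one, so $H^2(\mathcal T)=0$. ∎

*Proof of Theorem 1.2.* Suppose that $S$ is non-normal for all members of the Kuranishi family. Near a general point of the base, the curves of Lemma 3.3 move in families. By the monomial normal form above, these families of pairs $(X,\Gamma)$ are locally trivial near a general point. So the Kodaira–Spencer map, which is surjective, factors through $H^1(\mathcal T)$. This contradicts Lemma 3.4.

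We may therefore assume that $S$ has isolated singularities. By [S3], such a pair $(X,S)$ deforms to a pair with quotient singularities and quasi-smooth $S$.

The rest is Beauville's argument [B]. Deformations of the pair are unobstructed. The cokernel of $H^1(T_X(-\log S))\to H^1(T_S)$ embeds in $H^2(\Omega^2_{\mathcal X})=\mathbb C$. By the local Torelli theorem, $S$ has Picard number one for a very general pair.

Finally, $X\setminus S$ is smooth and affine. So restriction on integral orbifold $H^2$ is injective with torsion free cokernel. Hence $\operatorname{Cl}(X)\simeq\operatorname{Cl}(S)$. ∎

## 4. The Sarkisov link

**4.1.** Let $g\ge13$. In §§4–6 we prove that $\operatorname{Cl}(X)\simeq\mathbb Z$ and that $X$ has the numerical type of a row of Table 1. We use descending induction on $d$, which takes finitely many values.

We may assume that Theorem 2.2 does not apply to $X$. So $q\le3$ or $X$ is in Table 2. By 2.5 we may also assume that $(X,S)$ is as in Theorem 1.2.

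Choose a singular point $P$ of index $r$. In Table 2, choose it with the indicated $r$. Let $f\colon Y\to X$ be the Kawamata blowup of $P$. Its exceptional divisor is $E=\mathbb P(1,c',r-c')$, where $cc'\equiv1\pmod r$. Put
$$H=-K_Y,\qquad u=H^2\cdot E=\frac1{c'(r-c')},\qquad\varepsilon=h^0(\mathcal O_E(1)),\qquad d_Y=H^3=d-\frac ur.$$
Then $H|_E=\mathcal O(1)$, $E|_E=\mathcal O(-r)$, $h^0(H)=g+2$ and $d_Y\ge2g-2\ge24$. Also $\varepsilon\le3$, with equality only for $r=2$. The proper transform $S_Y\in|H|$ is a Du Val K3 surface of Picard number 2.

**4.2. Lemma.** *The divisor $H$ is nef, and $H^2\cdot F>0$ for every prime divisor $F$. The system $|H-E|$ has no fixed component other than possibly $E$, and*
$$h^0(H-E)=g+2-\varepsilon\ge12.$$

*Proof.* Clearly $h^0(H-E)\ge g+2-\varepsilon\ge g-1$, and these sections restrict injectively to $S_Y$. Suppose that they all vanish on a curve in $S_Y$ other than $E\cap S_Y$. Then $S$ carries a divisor $D\equiv jA$ with $j<q$ and $h^0(D)\ge g-1$.

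For $q\le5$, inequality (2.2) gives $h^0(D)\le2+\frac8{25}d<g-1$. In case (j), $h^0(D)\le p_6<g-1$. So there is no such curve.

This proves the assertion on fixed components, and it shows that $(H-E)|_{S_Y}$ is nef. Since $(r+1)H=(H-E)-rf^*K_X$, the divisor $H|_{S_Y}$ is ample. The first assertion follows.

Finally, $(H-E)^2\cdot S_Y=d_Y-2u-ru>0$. Vanishing on $S_Y$, together with $H^1(\mathcal O_Y(-E))=0$, gives $H^1(Y,H-E)=0$. This yields the formula for $h^0$. ∎

The two-ray game now gives a Sarkisov link
$$X\xleftarrow{\ f\ }Y\overset{\chi}{\dashrightarrow}\bar Y\xrightarrow{\ \bar f\ }Z.$$
Here $\chi$ is a composition of flops and flips, and $\bar f$ is a Mori contraction. We identify divisor classes on $Y$ and $\bar Y$.

**4.3. Lemma.** *Let $D$ be the $\bar f$-exceptional divisor or the pullback of an ample divisor on $Z$. Then $(H^2\cdot D)_Y\le(H^2\cdot D)_{\bar Y}$. Moreover, $(D^3)_Y<(D^3)_{\bar Y}$ unless $\chi$ is an isomorphism.*

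*Proof.* Consider one step of $\chi$, with contracted curve $C$. Products involving a class pulled back from its base do not change. Hence $D_1\cdot D_2\cdot D_3$ decreases by $\kappa\prod(D_i\cdot C)$ for some constant $\kappa$. By the negativity lemma the cube of an ample divisor strictly decreases, so $\kappa>0$. It remains to note that $H\cdot C\ge0$ and $D\cdot C<0$ at every step. ∎

**4.4.** Assume that $\bar f$ is birational, with exceptional divisor $F$ of discrepancy $\gamma$. Write $F\equiv\frac kq(H-\tau E)$, where $k\ge1$ is an integer. Put
$$\lambda=(H^2\cdot F)_Y=\tfrac kq(d_Y-\tau u).$$

The cone of curves of $S_Y$ is spanned by $E\cap S_Y$ and by $H-\tau'E$ for some $\tau'\ge\tau$. The second ray is either isotropic or contains a curve of self-intersection at least $-2$. Since $\operatorname{Cl}(S)=\operatorname{Cl}(X)$, we get $(H-\tau'E)^2\cdot S_Y\ge-2q^2$. As $r/u\ge r(r-1)$, this implies
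$$2\tau u+r(r-1)(\tau u)^2\le d_Y+2q^2.\tag{4.1}$$
Substituting the data, we find:

- $\lambda>6.5$ if $q\le3$, and $\lambda>10$ if $q\le2$;
- $\lambda>6.5$ and $d_Y>27$ in cases (a)–(i);
- $\lambda>4k$ and $d_Y>28.5$ in case (j).

Lemma 4.3, applied to $-\bar f^*K_Z=H+\gamma F$, gives
$$d_Z:=(-K_Z)^3\ge d_Y+\gamma\lambda.\tag{4.2}$$

If $\bar f(F)$ is a curve, then $\gamma=1$. If it is a point $Q$, we claim that
$$\lambda\le(H^2\cdot F)_{\bar Y}\le2\gamma.\tag{4.3}$$
The transforms of $S$ on $\bar Y$ and $Z$ are Du Val K3 surfaces. Let $\Phi$ be the pullback of $F$ to their minimal resolution, and let $\Phi_0$ be the fundamental cycle over $Q$. Functions vanishing at $Q$ vanish on $F$, so $\Phi\le\Phi_0$. Both cycles are anti-nef over $Q$. Hence $\Phi^2\ge\Phi\cdot\Phi_0\ge\Phi_0^2=-2$. Since $(H^2\cdot F)_{\bar Y}=-\gamma\Phi^2$, the claim follows.

In both cases $d_Z>d$ and $g(Z)\ge g$. By induction, *$Z$ has a numerical type from Table 1*. Outside rows 8°, 9° and 13°, it is the variety listed there, by Theorem 2.2.

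**4.5. Proposition.** *The morphism $\bar f$ does not contract a divisor to a point.*

*Proof.* Suppose that it does. Then $\gamma>1$ by (4.3). A divisorial extraction from a quotient point of index $n>1$ has discrepancy $1/n$ [Ka]. So $Q$ is not such a point.

First assume that we are not in case (j). Then $d_Z\ge24+\lambda^2/2>45$. So $Z$ is $\mathbb P^3$, the smooth quadric, $\mathbb P(1^3,2)$ or $\mathbb P(1^2,2,3)$, and $Q$ is a smooth point. By [Kk], $\bar f$ is a weighted blowup with weights $(1,w_1,w_2)$, and $\gamma=w_1+w_2$.

From $6.5<\lambda\le\gamma^2/w_1w_2$ we get $\gamma\ge6$. Now (4.2) forces $Z=\mathbb P^3$, $\gamma=6$, $d_Y<25$ and $\lambda<7$. Hence $q=3$ and $k=1$. The class $H+6F$ is divisible by 4, but its image on $X$ is numerically $9A$. This is a contradiction.

Now consider case (j). The group $\operatorname{Cl}(Y)$ has basis $E$ and $\Theta=f^*A-\frac7{12}E$. Here $\Theta$ is effective and $H=7\Theta+4E$. Let $\Theta$ and $E$ map to $sA_Z$ and $eA_Z$, where $A_Z$ is the ample generator of $\operatorname{Cl}(Z)$. Then $q(Z)=7s+4e$ and $F\sim e\Theta-sE$, so $k=e$.

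If $e\ge2$, then $q(Z)\ge8$ and $d_Z>60$, which is impossible. So $e=1$ and $q(Z)=4$ or $11$. In these rows all non-Gorenstein points are quotients, so $Z$ is factorial at $Q$. Thus $\bar f^*A_Z\sim E+\delta F$ with $\delta\in\mathbb Z$, and $\gamma=q(Z)\delta-7$.

If $q(Z)=11$, then $\gamma\ge4$ and $d_Z>44.5$, whereas $d_Z=1331/30$. If $q(Z)=4$, then (4.2) and (4.3) give $\gamma=5$, $\delta=3$ and $Z=\mathbb P^3$. But then $p_3\ge h^0(A_Z)=4$, contrary to Lemma 2.4. ∎

**4.6. Lemma.** *If $\bar f$ contracts $F$ to a curve, then $\operatorname{Cl}(X)\simeq\operatorname{Cl}(Z)$, $H-E\sim q\bar f^*A_Z$ and $q(Z)>q$.*

*Proof.* For a general fibre $C$ of $F$, we have $H\cdot C=1$, and $E\cdot C$ is a positive integer. Since $F$ is not a fixed component of $|H-E|$, we get $E\cdot C=1$. Hence $\operatorname{Cl}(Y)=\bar f^*\operatorname{Cl}(Z)\oplus\mathbb ZE$, and $H-E$ lies in the first summand. Finally, $-K_Z\sim qA_Z+\bar f_*E$. ∎

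**4.7. Corollary.** *Let $\operatorname{Cl}(X)=\mathbb Z\cdot A$, $q\ge3$ and $p_1\ge1$. Put $\Theta=f^*A-\frac arE$ and $m=(qa-1)/r$, so that $H=q\Theta+mE$. Then $\Theta$ is numerically trivial over $Z$, and one of the following holds:*

- *$m=1$;*
- *$m=2$, and $\bar f$ is a fibration with general fibre $\mathbb P^1$ or $\mathbb P^1\times\mathbb P^1$;*
- *$m=3$, and $\bar f$ is a fibration with general fibre $\mathbb P^2$.*

*If $p_1\ge2$, then $\Theta=\bar f^*A_Z$, and $Z$ is $\mathbb P^1$, $\mathbb P^2$, $\mathbb P(1,1,2)$ or a threefold of Table 1 of index greater than $q$. If moreover $m=1$, then*
$$h^0(Z,qA_Z)=g+2-\varepsilon.\tag{4.4}$$

*Proof.* The classes $\Theta$ and $E$ form a basis of $\operatorname{Cl}(Y)$. We have $h^0(\Theta)=p_1$ and $0<m<q$. The birational case follows from Lemma 4.6.

For a fibration, restrict to a general fibre. The image of $\operatorname{Cl}(Y)$ is cyclic, and $H$ maps to at most three times its generator. As $\Theta$ is effective and $E$ restricts to an ample class, $\Theta$ restricts trivially. This gives the list.

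If $Z$ is a surface, then it has only singularities of type $A$ [MP], and $\Theta$ generates $\operatorname{Cl}(Z)$. Such surfaces are listed in [P3, §2]. Only $\mathbb P^2$ and $\mathbb P(1,1,2)$ have $h^0(A_Z)\ge2$. ∎

## 5. The cases $q\le3$

**5.1.** Suppose that $\bar f$ is a fibration. On its fibres $H\equiv\tau E$, where $\tau\ge1$ because $H-E$ is effective. A nonzero effective vertical divisor $D$ satisfies $D\equiv\frac kq(H-\tau E)$ with $k\ge1$ an integer. By Lemma 4.3,
$$24\le d_Y\le\tfrac qk(H^2\cdot D)_{\bar Y}+\tau.\tag{5.1}$$

If $Z=\mathbb P^1$, take $D$ to be a fibre, so that $H^2\cdot D\le9$. Here $\tau\in\{\frac32,2,3\}$, since $\tau=1$ would give $h^0(H-E)\le q+1$.

If $Z$ is a surface, then $\tau\in\{1,2\}$ and $Z$ is a Du Val del Pezzo surface [MP]. Take $D=\bar f^*L$ for a curve $L$ of minimal degree. Then $H^2\cdot D\le-4K_Z\cdot L$. The right-hand side is 12 for $\mathbb P^2$, 8 for $\mathbb P(1,1,2)$, and 4 otherwise.

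**5.2. The case $q\le2$.** If $\bar f$ is a fibration, then (5.1) gives $q=2$, $Z=\mathbb P^2$ and $H\sim2D+\tau E$. For $\tau=1$ we get $h^0(H-E)=6$, contrary to Lemma 4.2. For $\tau=2$ the class $H|_E=\mathcal O(1)$ is divisible by 2, which is absurd.

So Lemma 4.6 applies. Then $\operatorname{Cl}(X)\simeq\mathbb Z$, $q(Z)>q$ and $h^0(qA_Z)\ge12$. By Table 1, $q=2$ and $Z$ is the quadric. Hence $p_1\ge5$, and Theorem 2.2(3) applies, contrary to 4.1.

**5.3. The case $q=3$ with torsion.** Choose $P$ as in Lemma 2.3. Then $E\simeq\mathbb P^2$ is divisible by 2 in $\operatorname{Cl}(Y)$. By Lemma 4.6, $\bar f$ is a fibration, and by parity $\tau=1$ or $\frac32$.

If $\tau=1$, then (5.1) gives $Z=\mathbb P^2$ or $\mathbb P(1,1,2)$. Thus $h^0(H-E)\le10$, contrary to Lemma 4.2.

If $\tau=\frac32$, then (5.1) gives $H\equiv3D+\frac32E$. On a line $C\subset E$ this reads $1=3D\cdot C-3$, which is impossible.

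**5.4. The case $q=3$ without torsion.** By 4.1 we have $13\le g\le20$. Formulas (2.4) and (2.5) give
$$g=9p_1-17+\sum\min(3b,r),\qquad p_1=5-\sum n_P,\qquad n_P=\tfrac32s_P+\ell_P(b).$$
By (2.3) we have $\sum r\le19$ and each $r\le14$. Hence $p_1=2$ or $3$.

For $b=1$, one finds $n_P=1$ if $r\equiv2$ and $n_P=0$ if $r\equiv1\pmod3$. The other values with $r\equiv1$ are:

- $r=7$ and $b=2,3$: $n_P=-1,3$;
- $r=10$ and $b=3$: $n_P=-3$;
- $r=13$ and $b=2,\dots,6$: $n_P=-1,0,-6,8,6$.

Suppose that all indices are $\equiv1\pmod3$. Then $\sum r\le15$ and $\sum n_P\in\{2,3\}$, so the point $(r,b)=(7,3)$ occurs. The only basket with $13\le g\le20$ is $(4,4,7)$. It has $d=405/14$, which gives equality in (2.1). This is a contradiction.

So there is a point $P$ with $r\equiv2\pmod 3$, that is, with $m=1$. Since $h^0(3A_Z)\ge12$, the variety $Z$ is 11°, 10° or 15°, with $h^0(3A_Z)=20$, $14$ or $13$. The first has $p_1=4$, which is excluded. In the other two cases $p_1=3$, and (4.4) gives
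$$\sum\min(3b,r)=g-10\le2+\varepsilon.$$

If $r>2$, then $\varepsilon\le2$. So $P$ is the only singular point and $b=1$. This gives $p_1=4$, a contradiction.

Thus every point with $r\equiv2$ has $r=2$, and $\sum\min(3b,r)\le5$. Together with $\sum n_P=2$, this forces $\mathbf B=(2,2)$. Then Theorem 2.2(4) applies, contrary to 4.1.

## 6. The cases (d)–(j)

Case (j) has $m=4$, which contradicts Corollary 4.7.

For $m=1$ we use (4.4). Its left-hand side takes only the following values that are at least 12:

- for $q=4$: 22 (15°), 15 ($\mathbb P^2$ and 14°), 13 (13°), 12 (12°);
- for $q=5$: 21 ($\mathbb P^2$), 17 (16°), 16 (19°), 12 ($\mathbb P(1,1,2)$).

In cases (d), (e), (f) we have $q=4$ and $g+2-\varepsilon=14,17,17$. In case (g) we have $q=5$ and $g+2-\varepsilon=18$. So these four cases do not occur.

Finally, let $q=4$ and $m=3$. Then $\bar f_*\mathcal O(E)$ is a vector bundle of rank 3 on $\mathbb P^1$. Hence
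$$M=\bigoplus_kH^0(k\Theta+E)\tag{6.1}$$
is a free module of rank 3 over a polynomial ring in two variables. It vanishes in negative degrees, and its dimensions in degrees $0,1,2$ are $1,2,p_2$. So $p_2\le5$, which excludes (h) and (i).

Only (a), (b) and (c) remain. They are the numerical types 8°, 9° and 13°. This completes the induction.

## 7. The cases 8°, 9° and 13°

**7.1. Construction.** Let $x_0,x_1,y,z$ have degrees $1,1,2,3$. Let $(\deg\xi,\deg t)$ be $(2,4)$, $(2,3)$ or $(3,4)$ in cases 8°, 9° or 13°, respectively. Put $\deg v=\deg t+1$.

Take forms $\phi,\alpha,\beta\in\mathbb C[x_0,x_1,y,z,\xi]$ of degrees $3$, $\deg t$ and $\deg t-1$. We require that $x_1\alpha+y\beta\notin(x_0,\,x_1z-y^2)$. In case 13° we also require that $\beta$ does not involve $\xi$. Define a ring $R'$ by the equations
$$x_1z-y^2=x_0\phi,\qquad x_0t=x_1\alpha+y\beta,\tag{7.1}$$
$$x_0v=y\alpha+z\beta,\qquad zt-yv=\phi\alpha,\qquad x_1v-yt=\phi\beta.$$
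These are the Pfaffians of the skew matrix with upper triangular rows $(-\beta,\alpha,t,v)$, $(x_0,x_1,y)$, $(y,z)$, $(\phi)$.

The locus $x_0\ne0$ is integral of dimension 4. By our requirement, the locus $x_0=0$ has dimension 3. So $R'$ is a Gorenstein domain of dimension 4, with canonical module $R'(-q)$, where $q=\deg\xi+2$.

The ideal $\mathfrak n=(x_0,x_1,y,z)$ has quotient $\mathbb C[\xi,t,v]$. Its Kustin–Miller unprojection [PaR] is a Gorenstein domain
$$R(\phi,\alpha,\beta)=R'[w],\qquad w\,\mathfrak n\subset R',\qquad\deg w=2\deg t-1.$$
Its canonical module is again the twist by $-q$. Its Hilbert series does not depend on $(\phi,\alpha,\beta)$.

**7.2. Lemma.** *In each case there is a triple for which $\operatorname{Proj}R(\phi,\alpha,\beta)$ is a ℚ-Fano threefold of the required type.*

*Proof.* In cases 8° and 9°, take $\phi=x_0\xi$, with $(\alpha,\beta)=(\xi^2+x_1^4,\,z)$ and $(z+x_1^3,\,\xi)$, respectively. Then
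$$x_0w=\alpha t+\beta v,\quad x_1w=t^2+\xi\beta^2,\quad yw=tv-\xi\alpha\beta,\quad zw=v^2+\xi\alpha^2.$$
In case 13°, put $\eta=\xi+x_1^3$ and take $(\phi,\alpha,\beta)=(\xi,\,x_1\eta,\,z)$. Then
$$x_0w=zv+\eta(x_1t+y\xi),\quad x_1w=t^2+\xi v,\quad yw=tv-\eta\xi^2,\quad zw=v^2+\eta\xi t.$$

The chart $x_0=1$ is $\mathbb A^3$ with coordinates $x_1,y,z$. The chart $x_1=1$ is a hypersurface $x_0t'=G(y,\xi)$, where $t'$ is a translate of $t$. In the three cases $G$ is $y^3+\xi^2+1$, $y^2+y\xi+1$ and $y^3+\xi+1$. So both charts are smooth and $x_0$ is prime. By Nagata's criterion the ring is factorial.

It remains to examine the curve $x_0=x_1=0$. At the $w$-point, the last four equations eliminate $x_0,x_1,y,z$. This leaves the singularity $\frac17(2,4,5)$, $\frac15(2,3,4)$ or $\frac17(3,4,5)$. At the other points of the curve, the Jacobian matrix has rank 4 in the following variables:

- 8°: $x_1,y,t,\xi$ along $\{y=z=t=v^2+\xi^5=0\}$;
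- 9°: $y,z,v,\xi$ along $\{y=z=v=t^2+\xi^3=0\}$, and $x_1,y,t,w$ along $\{y=\xi=t=zw-v^2=0\}$;
- 13°: $x_0,z,t,v$ along $\{y=z=t^2+\xi v=tv-\xi^3=v^2+\xi^2t=0\}$.

The only further point with nontrivial stabilizer is the $z$-point in case 9°, of type $\frac13(1,1,2)$. So the singularities are terminal and the basket is the required one. ∎

**7.3. Lemma.** *Let $X$ have one of these three types, and put $R=\bigoplus H^0(kA)$. Suppose that $R$ contains elements $x_0,x_1,y,z,\xi,t$ satisfying (7.1) for a triple as in 7.1, and that they generate a subring of dimension $4$. Then $R=R(\phi,\alpha,\beta)$.*

*Proof.* The ring $R$ is factorial, and $x_0,x_1$ are coprime. The identity $x_1(y\alpha+z\beta)=x_0(yt+\phi\beta)$ shows that $v\in R$. So $R'\subset R$. Since $x_0w$ and $x_1w$ lie in $R'$, also $w\in R$. By Lemma 7.2, (2.4) and (2.5), the rings $R$ and $R'[w]$ have the same Hilbert series. ∎

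We now produce the relations (7.1) for $X$ as in 4.1. Put $R_{k,j}=H^0(Y,k\Theta+jE)$. This is a subspace of $R_k$, equal to $R_k$ for $j\ge\lfloor ka/r\rfloor$. Restriction to $E$ embeds $R_{k,j}/R_{k,j-1}$ in $H^0(\mathcal O_E(ka-jr))$. We write $\zeta_i$ for the coordinate of weight $i$ on $E$.

**7.4. The case 8°.** Here $E=\mathbb P(1,3,4)$ and $a=2$. We have $h^0(4A_Z)=15$ and $p_1=2$. By §6, $Z$ is of type 14°, and so $F\sim\Theta-E$.

On $Y$ we have $\Theta^3=\frac37-\frac2{21}=\frac13=A_Z^3$. By Lemma 4.3, $Y=\bar Y$. So $\Theta$ is nef and big, and $H^1(k\Theta-E)=0$ for $k\ge0$. Thus the ring $\bigoplus R_{k,0}$ of $Z$ maps onto $\bigoplus H^0(\mathcal O_E(2k))$. The kernel is generated by the equation $x_0$ of $\bar f(E)$.

Let $x_1,y,z,\xi$ be lifts of $\zeta_1^2,\ \zeta_1\zeta_3,\ \zeta_3^2,\ \zeta_4$. This gives the first relation of (7.1).

As an element of $R_{1,-1}$, the section $x_0$ restricts to a nonzero form of degree 9. We can write this form as $\zeta_1\alpha+\zeta_3\beta$. Choose $t\in R_{4,1}$ restricting to $\zeta_1$. Then $x_0t-x_1\alpha-y\beta\in x_0R_{4,0}$. Adjusting $t$ gives the second relation.

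**7.5. The case 13°.** Here $E=\mathbb P(1,2,5)$, $a=3$ and $(p_1,\dots,p_4)=(2,4,8,13)$. Since $\dim R_{2,0}=4$, Corollary 4.7 gives $Z=\mathbb P(1,1,2)$. Hence $K:=\bigoplus R_{k,0}=\mathbb C[x_0,x_1,y]$, and $K$ is algebraically closed in $R$.

The divisor $E$ dominates $Z$. So we may assume that $x_0,x_1,y$ restrict to $\zeta_1^3,\ \zeta_1\zeta_2,\ \zeta_1\zeta_5+\mu\zeta_2^3$ for some constant $\mu$.

Counting dimensions gives $R_3/K_3=H^0(\mathcal O_E(2))$ and $R_4/K_4=H^0(\mathcal O_E(5))$. Let $z,\xi,t$ be lifts of $\zeta_1^2,\ \zeta_2,\ \zeta_5$. Then
$$x_1z-x_0\xi\in K_4,\qquad yz-x_0t-\mu x_1^2\xi\in K_5\subset(x_0,x_1)K.$$
The first expression must involve $y^2$. Otherwise factoriality would give $z\in K_3+x_0R_2=K_3$. After rescaling $z,\xi,t$ and adding elements of $K$ to them, we obtain (7.1) with $\phi=\xi$ and $\beta=z$.

**7.6. The case 9°.** Here $E=\mathbb P(1,2,3)$, $a=4$, $(p_1,p_2,p_3)=(2,5,10)$ and $\dim R_{4,2}=16$. Let $x_0,x_1$ be a basis of $R_1$.

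The module (6.1) has generators $1,y,\xi$ of degrees $0,2,2$. They are coordinates on a general fibre $\mathbb P^2$. So $x_0,x_1,y,\xi$ are algebraically independent, and $(x_0:x_1),(y:\xi)$ map $E$ birationally to $\mathbb P^1\times\mathbb P^1$. Choose the bases so that the restrictions of $x_1$ and $y$ do not involve $\zeta_3$. Then $x_0$ or $\xi$ must involve it.

We have $R_3/R_{3,1}=H^0(\mathcal O_E(2))$. Let $W$ be a complement to $R_{3,1}$ in $R_3$. The space $R_{4,2}/R_{4,1}$ has dimension 5, while $R_1\otimes W$ and the quadrics in $y,\xi$ have total dimension 7. By factoriality there is no relation inside $R_1\otimes W$. So there is a pencil of quadrics $G$ with
$$G(y,\xi)\equiv x_0w_0+x_1w_1\pmod{R_{4,1}},\qquad w_0,w_1\in W.$$

Suppose that $\xi$ does not involve $\zeta_3$. Then $x_0$ does, and $w_0=0$ for every $G$. Hence $(x_0^2:y:\xi)$ maps the prime divisor $\{x_1=0\}$ into two different conics, and so into a line. Then a nontrivial linear combination of $x_0^2,y,\xi$ is divisible by $x_1$, which is false.

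So $\xi$ involves $\zeta_3$. Comparing powers of $\zeta_3$, we see that the pencil is $\langle y^2,y\xi\rangle$, that $x_0$ involves $\zeta_3$, and that
$$y^2\equiv x_1z,\qquad y\xi\equiv x_0t-x_1\alpha,\qquad z,t,\alpha\in W.$$
On $E$ we have $y=\zeta_1t$ up to a constant.

We claim that $z$ and $t$ are independent. Otherwise these relations show that $\zeta_1$ divides the restrictions of both $x_0$ and $x_1$ to $E$.

On the other hand, the curves $x_0=0$ and $x_1=0$ on $S$ have no common component, and their intersection number is $28/15$. The point of index 3 contributes at least $2/3$. At $P$ the surface $S$ is $\{\zeta_1=0\}$, and $x_0,x_1\in(\zeta_2^2,\zeta_3^3)$ on it. So $P$ contributes at least $6/5$. As $28/15=2/3+6/5$, the sections $x_0,x_1$ generate this ideal. Thus one of them contains $\zeta_2^2$, which proves the claim.

So $z,t$ form a basis of $W$. We absorb the terms from $R_{4,1}$ into $z,t,\alpha,\phi$, and remove $t$ from $\alpha$ by a linear change of $x_0$. This gives (7.1) with $\beta=\xi$.

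*Proof of Theorem 1.1.* By §§4–6, $X$ has the numerical type of a row of Table 1. Outside rows 8°, 9° and 13°, Theorem 2.2 identifies $X$, and these twenty families are known to exist.

In the three remaining rows, 7.3–7.6 show that a small deformation of $X$ is $\operatorname{Proj}R(\phi,\alpha,\beta)$. These varieties form a flat family over an open subset of a vector space. The ℚ-Fano members form an open subset of this base, which is nonempty by Lemma 7.2. So each of the three rows is a single deformation family. ∎
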